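\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=30mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{theor}{Theorem}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ind}{\mathbf 1}
\newcommand{\us}{\underline\sigma}
\newcommand{\os}{\overline\sigma}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}

\title{\large\bfseries EFFECTS OF RECOLLISIONS ON THE DIFFUSION OF A HEAVY BODY
IN A ONE-DIMENSIONAL IDEAL GAS:\\ A PROOF OF THE SZ\'ASZ--T\'OTH CONJECTURE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a body of mass $M$ on the line, colliding elastically with an ideal gas
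of unit masses in thermal equilibrium. Sz\'asz and T\'oth proved in 1987 that its
rescaled position $A^{-1/2}Q_{At}$ converges to a Wiener process of variance
$\sqrt{\pi/8}$ when $A^{1/2+\epsilon}\ll M\ll A$, and conjectured the same limit
whenever $1\ll M\ll A$. We prove this conjecture. We also determine how the
limiting variance depends on a large fixed mass: it equals
$\sqrt{\pi/8}\,\bigl(1+\frac1{2M}+O(M^{-2}\log^2M)\bigr)$. The proof confines the
recolliding particles to a thin region of phase space and bounds their influence
for arbitrarily long times, with explicit control of the dependence on $M$.
\end{abstract}

\tableofcontents

\section{Introduction}

A heavy body of mass $M$ in a fluid at unit temperature is commonly described by
the Langevin equation
\begin{equation}\label{langevin}
M\,dV_t=-\gamma V_t\,dt+\sqrt{2\gamma}\,dW_t ,
\end{equation}
where $\gamma$ is the friction coefficient and $W$ is a standard Wiener process.
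Over times much longer than $M$, the position $Q_t$ of the body then behaves as a
Wiener process of variance $2/\gamma$. The simplest mechanical system in which
this picture can be tested is the one-dimensional Rayleigh gas. The body collides
elastically with free particles of unit mass, density and temperature, and only
the initial state is random.

For $M=1$, Harris \cite{Ha} and Spitzer \cite{Sp} obtained a Wiener limit of
variance $\os^2=\sqrt{2/\pi}$. Holley \cite{Ho} derived \eqref{langevin}, with
$\gamma=4\sqrt{2/\pi}$, for $M\to\infty$ and times of order $M$; see \cite{DGL}
for three dimensions. Sinai and Soloveichik \cite{SS} and Sz\'asz and T\'oth
\cite{ST86} showed that, for every mass, the limit points of $\E Q_t^2/t$ lie
between $\us^2=2/\gamma=\sqrt{\pi/8}$ and $\os^2$.

Sz\'asz and T\'oth \cite{ST87} then coupled the body to a Markov process and
proved that
\begin{equation}\label{conj}
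A^{-1/2}Q_{At}\Longrightarrow \us\,W_t\qquad(A\to\infty)
\end{equation}
when $A^{1/2+\epsilon}\ll M\ll A$, that is, for times up to almost $M^2$. The
theory they proposed predicts \eqref{conj} in the whole range $1\ll M\ll A$. This
conjecture and the dependence of the limiting variance on $M$ are both recorded
as open in \cite[Sections 3.3 and 3.4]{BTT}, and we know of no published solution
of either. The mass dependence has been studied numerically \cite{Kh,BCF,BTT}.
Other rigorous results for long times confine the body by barriers \cite{ET} or
remove the slow particles by a velocity cutoff \cite{Ch}.

The obstacle is that a slow particle can return to the body after an arbitrarily
long time. In the mean-field theory of friction such recollisions produce power
laws \cite{CMP}. Sisti and Ricciuti \cite{SR}, studying a hollow cylinder, located
the particles responsible as follows. A recolliding particle travels at the mean
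velocity of the body between its two collisions. Hence an a priori bound on the
path of the body bounds the distance between the two, and the memory is carried
by a layer of trapped particles which behaves as in one dimension. A similar
confinement holds here. With a diffusive bound in place of their integrable
one, the layer becomes the region $|xv|\le\log^4T$ of phase space, where $T$ is
the time of observation.

We prove \eqref{conj} for all $1\ll M\ll A$. We also prove that, for every
sufficiently large $M$,
\begin{equation}\label{expansion}
\sigma_M^2:=\lim_{t\to\infty}\frac{\E Q_t^2}{t}
=\sqrt{\frac\pi8}\,\Bigl(1+\frac1{2M}+O\Bigl(\frac{\log^2M}{M^2}\Bigr)\Bigr).
\end{equation}
Thus the lower bound of \cite{SS,ST86} is sharp as $M\to\infty$, and it is strict
for every large finite mass.

The mechanism is the following. The trapping region holds only a power of
$\log T$ particles, so it suffices to show that each of them has a small effect on
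the law of $Q_T/\sqrt T$. Fast particles never return. They act as a fresh noise,
and since they are many, each has a small effect. As the collision rule is linear,
two fast particles can compensate exactly for a small change in a slow particle
that is about to be hit. So slow particles near the body also have a small effect,
at typical times. However, a very slow particle is first reached at an atypical
time, when the body is at a record position. We handle these times by a
persistence estimate based on the conservation laws.

\section{The model}

\subsection{Main features}

The body is a point of mass $M>1$ with position $Q_t$, $Q_0=0$, and velocity
$V_t$. Gas particles pass through each other. A collision changes the velocities
$V$ of the body and $v$ of the particle into
\begin{equation}\label{coll}
V'=aV+(1-a)v,\qquad v'=(1+a)V-av=V+V'-v,\qquad a=\frac{M-1}{M+1}.
\end{equation}
We identify a point $z=(x,v)$ with the line $t\mapsto x+vt$. The four lines
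involved in a collision pass through one point of space-time, so \eqref{coll}
holds for lines as well as for velocities. Note that $V'$ lies between $V$ and
$v$. A particle never changes side. Its velocity can only decrease if it is on
the left of the body, and only increase if it is on the right.

The state at time $t$ is $\xi_t=(V_t,\omega_t)$, where $\omega_t$ is the set of
points $(x,v)$ of the gas, with $x$ measured from $Q_t$. We write
$\xi=(V,\omega)$ for $\xi_0$. A point is \emph{incoming} if $xv<0$ and
\emph{outgoing} otherwise. Under $\PP$, the velocity $V$ is centred Gaussian with
variance $1/M$, and $\omega$ is an independent Poisson process with intensity
\[
\lambda(dz)=f(v)\,dx\,dv,\qquad f(v)=(2\pi)^{-1/2}e^{-v^2/2}.
\]
We have $\int|v|f=\os^2$, $\int v^2f=1$ and $\int|v|^3f=\us^{-2}$.

Almost surely the dynamics exists for all times, with finitely many collisions in
bounded intervals and no multiple collisions, and $(\xi_t)$ is stationary
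\cite{SS,ST86,ST87}. Its law is invariant under time reversal and under
reflection of space.

We write $\xi+z$ for the state with a particle added at $z$, and
$D_zG=G(\xi+z)-G(\xi)$. We use the Mecke formula and the Poincar\'e inequality
for Poisson processes \cite[Chapters 4 and 18]{LP}:
\begin{equation}\label{poisson}
\E\sum_{z\in\omega}G(z,\xi)=\int\E\,G(z,\xi+z)\,\lambda(dz),\qquad
\E\Var(G\mid V)\le\int\E|D_zG|^2\,\lambda(dz).
\end{equation}
By the first formula, the dynamics remains well defined after adding finitely
many particles, for almost every choice of them.

\subsection{Recollision terms}

We fix the absolute constants
\[
\eps=10^{-8},\qquad k=20/\eps,\qquad \eps_0=\eps/(10^5k^4),\qquad M_0=300/\eps_0 .
\]
From now on $M\ge M_0$. The letter $C$ denotes absolute constants, $T$ is larger
than an absolute constant, and
\[
\ell=\log T,\qquad R=\sqrt{2\eps_0\ell}\ \ge1 .
\]
The following a priori bounds are proved in Appendix \ref{appA}.

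\begin{lem}\label{apriori}
For all $t,\eta>0$,
\begin{equation}\label{speed}
\PP\Bigl(\sup_{0\le s\le t}|V_s|\ge\eta\Bigr)\le C(1+t)e^{-M\eta^2/4}.
\end{equation}
Moreover $\PP(\cR^c)\le T^{-100}$, where $\cR$ is the event that
\[
|V_t|<R,\qquad |Q_t-Q_s|\le\ell^2\sqrt{|t-s|}\qquad\text{for all }s,t\in[-2T,2T].
\]
\end{lem}

The next lemma is our counterpart of the trapping lemma \cite[Lemma 3.2]{SR}. Put
\[
K=\{(x,v):\ |v|\le R,\ |xv|\le\ell^4,\ |x|\le2\ell^2\sqrt T\},
\qquad\text{so that}\quad\lambda(K)\le C\ell^5 .
\]

\begin{lem}\label{trap}
Suppose that $\cR$ holds and let $t\neq t'$ belong to $[-2T,2T]$. If a line meets
the path of the body at time $t'$, and its coordinates $(x,v)$ relative to the
body at time $t$ satisfy $xv(t'-t)\ge0$, then $(x,v)\in K$. In particular, a
particle stays in $K$ between any two of its collisions in $[-2T,2T]$.
\end{lem}

\begin{proof}
The two terms of $Q_{t'}-Q_t=x+v(t'-t)$ have the same sign. With $s=|t'-t|\le4T$
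we get $|x|+|v|s\le\min(Rs,\ell^2\sqrt s)$, which gives all three bounds.
\end{proof}

Thus, on $\cR$, deleting outgoing particles outside $K$ does not change the path
on $[0,2T]$. Deleting incoming particles outside $K$ does not change it on
$[-2T,0]$.

We combine this with an elementary fact. Let $\xi^0,\xi^-,\xi^+$ be independent
and let $|Y|,|F|\le1$. Suppose that, outside an event of probability $\rho$, $Y$
agrees with a function of $(\xi^0,\xi^-)$ and $F$ with a function of
$(\xi^0,\xi^+)$. Then
\begin{equation}\label{markov}
\E[YF]=\E\bigl[Y\,\E[F\mid\xi^0]\bigr]+O(\rho).
\end{equation}
The same reasoning applies when a particle is added in $K$, because
\eqref{poisson} gives
\begin{equation}\label{added}
\int_K\PP(\xi+z\notin\cR)\,\lambda(dz)=\E[\omega(K)\ind_{\cR^c}]\le T^{-49}.
\end{equation}

We also need a quantitative form of the representation, due to \cite{SS}, of the
displacement through two asymptotically Gaussian variables. Let $g$ be even with
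$0\le g(v)\le1+|v|$, and put $\tilde g(v)=g(v)\sgn v$. For $0\le s\le n\le T$ set
\[
X_g(s)=\sum_{(x,v)\in\omega_0}\tilde g(v)\,\ind\{0<-x/v\le s\},\qquad
Z_g(s)=\sum_{(x,v)\in\omega_n}\tilde g(v)\,\ind\{n-s<x/v\le n\}.
\]
These are centred compound Poisson processes whose laws do not depend on $M$, and
\begin{equation}\label{cov}
\E[X_g(s)X_{g'}(s)]=\E[Z_g(s)Z_{g'}(s)]=s\int gg'|v|f\,dv .
\end{equation}
Let $\mathcal C_s$ be the set of particles that collide during $[0,s]$, and let
$v(t)$ be the velocity of a given particle at time $t$. The next lemma is proved
in Appendix \ref{appB}.

\begin{lem}\label{count}
Fix $g$, $s$ and $n$. Outside an event of probability $T^{-90}$, the following
hold with errors at most $T^{1/4}\ell^3$:
\begin{gather}
\sum_{\mathcal C_s}\bigl(\tilde g(v(0))-\tilde g(v(s))\bigr)\simeq X_g(s)-Z_g(s),
\label{count1}\\
2Q_s\simeq X_1(s)+Z_1(s),\qquad M(V_s-V_0)\simeq X_{|v|}(s)-Z_{|v|}(s).
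\label{count2}
\end{gather}
\end{lem}

\section{The full problem}

\subsection{The theorems and solution strategy}

Our first result is the conjecture of Sz\'asz and T\'oth.

\begin{theor}\label{thm1}
Let $M=M(A)\to\infty$ and $M(A)/A\to0$. Then $(A^{-1/2}Q_{At})_{t\ge0}$ converges
weakly in $C[0,\infty)$ to $\us W$. Moreover, for every $t$,
\begin{equation}\label{pathwise}
A^{-1/2}\bigl(Q_{At}-\us^2X_{|v|}(At)\bigr)\to0\quad\text{in }L^2 .
\end{equation}
\end{theor}

It will follow from an estimate that holds uniformly in the mass and in time.

\begin{theor}\label{thm2}
There is an absolute constant $C$ such that, for all $t\ge M\ge M_0$,
\begin{equation}\label{main}
\Bigl|\frac{\E Q_t^2}{t}-\us^2\Bigl(1+\frac1{2M}\Bigr)\Bigr|
\le C\Bigl(\frac{\log^2M}{M^2}+\frac Mt+t^{-1/3}\Bigr).
\end{equation}
For every $M\ge M_0$ the limit $\sigma_M^2$ exists, and it satisfies
\eqref{expansion}.
\end{theor}

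We treat separately the times above and below a large power of $M$. Above it, the
displacement decouples from the past.

\begin{prop}\label{decouple}
Let $c=\eps/10$. There is an absolute constant $p$ with the following property.
If $T\ge M^p$, $|\theta|\le\ell T^{-1/2}$, $0\le r\le T$, and $Y$ is a function of
the path on $[-T,0]$ with $|Y|\le1$, then
\[
\bigl|\E[Ye^{i\theta Q_r}]-\E Y\;\E e^{i\theta Q_r}\bigr|\le T^{-c}.
\]
\end{prop}

Below it, the variance can be computed.

\begin{prop}\label{poly}
For every $q\ge2$, estimate \eqref{main} holds for $M\le t\le M^q$, with a
constant depending only on $q$.
\end{prop}

Until the end of Section \ref{secmemory} we assume $T\ge M^p$, and we write
$X\lesssim Y$ for $X\le C(M\ell)^CY$. The exponent $p$ is chosen last, so large
that each of the finitely many factors $C(M\ell)^C$ is at most $T^{\eps/100}$.

A particle is \emph{slow} if $|v|\le R$, and \emph{fast} otherwise. The \emph{slow
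state} $\zeta_t$ consists of $V_t$ and the slow points of $\omega_t$. We regard a
function $\phi$ of $\zeta=\zeta_0$ also as a function of $\xi$, and we set
\[
\Psi_s(\xi)=|\phi(\zeta_s)-\phi(\zeta_0)|^2,\qquad
\cE(\phi)=\sup_{0\le s\le1}\E\Psi_s .
\]
Let $F_r=e^{i\theta Q_r}$ for $r\ge0$ and $F_r=1$ for $r<0$. Let
$\phi_r=\E[F_r\mid\zeta]$ be obtained by integrating out the fast particles.

\begin{lem}\label{dirichlet}
$\int_0^T\cE(\phi_r)\,dr\le C\ell^2$.
\end{lem}

\begin{proof}
On $\cR$, the fast incoming particles do not affect $(\zeta_s)_{-2T\le s\le0}$, and
the fast outgoing ones do not affect the path on $[0,2T]$. So \eqref{markov}
applies with $\xi^0=\zeta$, and by stationarity it applies at any time.

Put $G(r)=\E|\phi_r|^2$ and let $0\le s\le1$. Using \eqref{markov} at time $s$,
\[
\E\bigl[\overline{\phi_{r+s}(\zeta_0)}\,e^{i\theta Q_s}\phi_r(\zeta_s)\bigr]
=\E\bigl[\overline{\phi_{r+s}}\,F_{r+s}\bigr]+O(T^{-100})=G(r+s)+O(T^{-100}).
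\]
Therefore
\[
\E\bigl|e^{i\theta Q_s}\phi_r(\zeta_s)-\phi_{r+s}(\zeta_0)\bigr|^2
=G(r)-G(r+s)+O(T^{-100}).
\]
The same identity for the pair $(r+s,1-s)$ gives $G(r+s)\ge G(r+1)-O(T^{-100})$.
Both $e^{i\theta Q_s}-1$ and $\phi_{r+s}-\phi_r$ have $L^2$ norm at most $|\theta|$.
Hence $\cE(\phi_r)\le3(G(r)-G(r+1))+C\ell^2/T$. Integrate, using $0\le G\le1$.
\end{proof}

\subsection{Computation of the effect of one particle}

In this section $\phi$ is any function of the slow state with $|\phi|\le1$. We
show that $\cE(\phi)$ controls the effect on $\phi$ of a particle close to the
body. We use two lengths,
\[
b=T^{-\eps},\qquad\delta=T^{-2\eps},
\]
and we call $\zeta$ \emph{isolated} if it has no particle within distance
$4M\delta$ of the body.

\begin{lem}\label{isolated}
Let $\tilde V$ be a copy of $V$ independent of $\xi$. Then
\begin{gather}
\int_\delta^{2\delta}dx\int_{-R}^Rdv\;
\E\bigl[\ind\{\zeta\text{ isolated},\ v\le V\le2R\}\,|D_{(x,v)}\phi|^2\bigr]
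\lesssim T^{5\eps}\cE(\phi),\label{iso1}\\
\E|\phi(V,\omega)-\phi(\tilde V,\omega)|^2\lesssim T^{5\eps}\cE(\phi)+\delta .
\label{iso2}
\end{gather}
\end{lem}

\begin{proof}
Put $s=M\delta/R$, and let $N$ be the set of lines that enter
$[-3M\delta,3M\delta]$ during $[0,s]$. Then $\lambda(N)\le7M\delta$. An isolated
$\zeta$ has no point in $N$, and the fast particles are independent of $\zeta$. So
in \eqref{iso1} we may restrict to $\{\omega(N)=0\}$, losing a factor $2$.

Let $z=(x,v)$ with $x\in[\delta,2\delta]$ and $-2R\le v\le V\le2R$. Add $z$ and two
particles $w_i=(x_i,v_i)$ with
\[
x_1\in[-\delta,0],\qquad x_2\in[10M\delta,11M\delta],\qquad v_1,-v_2\in[30R,33R].
\]
All three lie in $N$. We claim that during $[0,s]$ the body has exactly three
collisions, with $w_1$, $z$ and $w_2$ in this order.

A collision with $w_i$ changes the velocity of the body by at most $72R/M$, so its
speed stays below $3R$ and it meets no line outside $N$. The particle $w_1$
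arrives by time $\delta/(28R)$, before the gap to $z$ can close, and raises the
velocity by at least $28R/M$. Thus $z$ is hit by time $M\delta/(7R)$, while $w_2$
arrives between the times $10M\delta/(36R)$ and $s$. Both $w_i$ leave with speed
above $3R$, and $w_2$ drives the body away from $z$. This proves the claim.

Let $e$ be the initial line of the body. By \eqref{coll}, its later lines and the
final line of $z$ are
\[
e_1=ae+(1-a)w_1,\quad e_2=ae_1+(1-a)z,\quad e_3=ae_2+(1-a)w_2,\quad
z'=(1+a)e_1-az .
\]
Let $d=(0,-R/M)$ and $\beta=a/(1-a^2)\le M/4$. Replace the three particles by
\[
\tilde z=z+d,\qquad\tilde w_1=w_1+\beta d,\qquad\tilde w_2=w_2-\beta d .
\]
Then $e_1$ changes by $ad/(1+a)$ and $e_2$ by $d/(1+a)$, so \emph{$z'$ and $e_3$ do
not change}. If $v_1,-v_2\in[31R,32R]$ and $v\ge-R$, the claim applies to both
triples. The slow states at time $s$ then coincide, and
\[
|\phi(\xi+z)-\phi(\xi+\tilde z)|^2\le
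2\Psi_s(\xi+z+w_1+w_2)+2\Psi_s(\xi+\tilde z+\tilde w_1+\tilde w_2).
\]

Integrate over $z$ and over these pairs $(w_1,w_2)$, which form a set of Lebesgue
measure at least $\delta^2$. Translations preserve Lebesgue measure, and on speeds
up to $33R$ that measure is at most $\lambda/f(33R)$. Since $\omega$ is Poisson,
\[
\int_{N^3}\E\bigl[\ind\{\omega(N)=0\}\Psi_s(\xi+z_1+z_2+z_3)\bigr]\,d\lambda^{\otimes3}
=6\,\E[\ind\{\omega(N)=3\}\Psi_s]\le6\,\cE(\phi).
\]
So \eqref{iso1} holds with $\phi(\xi+z)-\phi(\xi+\tilde z)$ in place of $D_z\phi$,
because $\delta^{-2}f(33R)^{-3}\le CT^{5\eps}$.

Now repeat the step $z\mapsto z+d$, which preserves the condition $v\le V$. After
at most $2M+1$ steps the added particle is fast, and $\phi$ ignores it. The
triangle inequality gives \eqref{iso1}.

For \eqref{iso2} we may assume $\omega(N)=0$ and $V^2+\tilde V^2\le R^2$, at a cost
$CM\delta$. Add only $w_1$. Changing $V$ by $\Delta$ and $v_1$ by $-(M-1)\Delta/2$
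leaves $e_1$ unchanged, and keeps $v_1$ in the allowed range if $|\Delta|\le2R/M$.
Pass from $V$ to $\tilde V$ through
\[
V\cos\frac{j\pi}{2\lceil M\rceil}+\tilde V\sin\frac{j\pi}{2\lceil M\rceil},
\qquad 0\le j\le\lceil M\rceil .
\]
Each of these variables has the law of $V$, and consecutive ones differ by at most
$2R/M$. As above, each step costs at most $C\delta^{-1}f(33R)^{-1}\cE(\phi)$ in
mean square.
\end{proof}

The probability that $\zeta$ is not isolated is far too large for our purpose, so
we must remove that restriction. Define
\begin{equation}\label{defJ}
J_\phi(\zeta,v)=\ind\{v\le V\}
\Bigl(\frac1b\int_b^{2b}|D_{(y,v)}\phi(\zeta)|^2\,dy-T^{-\eps/2}\Bigr)_+\le4 .
\end{equation}

\begin{lem}\label{cluster}
$\int_{-R}^R\E J_\phi(\zeta,v)\,dv\lesssim T^{10\eps}\cE(\phi)+T^{-10}$.
\end{lem}

\begin{proof}
Put $s=3Mb/R$, and let $N$ be the set of lines that enter $[-3Rs,3Rs]$ during
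$[0,s]$. Then $\lambda(N)\le21Mb\le T^{-\eps/2}$. Outside an event of probability
$2T^{-10}$, we have $|V|\le R$ and $N$ holds at most $k$ slow particles, which we
call the neighbours. As before, we may also assume that $N$ holds no fast
particle. Let $v\le V$. We shall add one fast particle that pushes the body
through its neighbours.

\emph{Choice of the push.} Let $B=100k^2R$. Add a particle $w$ with velocity
$v_1\in[B,2B]$ that hits the body at a time $t_1\in[0,b/(4R)]$. In these variables
Lebesgue measure is $(v_1-V_{t_1-})\,dt_1\,dv_1$.

Left neighbours always have velocity at most $R$, and right neighbours at least
$-R$. The push raises the velocity of the body by an amount between $(B-R)/M$ and
$R$, and $w$ leaves with velocity below $-2R$. Hence $|V_t|\le R$ before $t_1$ and
$|V_t|\le2R$ on $[t_1,s]$. Lines outside $N$ stay at distance at least $Rs$ from
the body.

By \eqref{coll}, the velocity of a neighbour varies monotonically in $[-5R,R]$ or
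in $[-R,5R]$. By conservation of momentum, the collisions with neighbours
therefore contribute at most
\[
h=6kR/M
\]
to the total variation of $V$. In particular $|V_t-U|\le h$ on $[t_1,s]$, where
$U=aV_{t_1-}+(1-a)v_1$.

Call $w$ admissible if $U$ differs by at least $4h$ from the velocity of each
neighbour at time $t_1$. For fixed $t_1$, $U$ ranges over an interval of length at
least $B/M\ge16kh$, so at least half of the values of $v_1$ are admissible. The
admissible set thus has $\lambda$-measure at least $bf(2B)\ge T^{-2\eps}$.

\emph{The motion after an admissible push.} By $v'=V+V'-v$, the velocity of a
neighbour still differs from $U$ by at least $2h$ after one collision. So each
neighbour collides at most once in $[t_1,s]$, and its speed relative to the body
is always at least $h$. The total time in $[t_1,s]$ during which some neighbour is
within $5M\delta$ of the body is at most $10kM\delta/h\le2M^2\delta/R$.

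Consider a line $z=(y,v)$ with $y\in[b,2b]$, and its gap $x_t=y+vt-Q_t$. Up to time
$t_1$ the gap stays in $[b/2,5b/2]$. Afterwards it decreases at a rate
\[
R/M\le(B-R)/M-h\le V_t-v\le3R,
\]
so it closes before time $s$. Let $t(y)$ be the time at which it equals $2\delta$.

Outside a set of $y$ of length $6M^2\delta$, no neighbour is within $5M\delta$ of
the body at time $t(y)$. The exceptional $y$ contribute at most
$24M^2\delta/b\le T^{-\eps/2}$ to the average in \eqref{defJ}, so they may be
discarded. For the other $y$ and all $t\in[t(y),t(y)+\delta/(3R)]$, the slow state
$\zeta_t$ of $\xi+w$ is isolated, $v\le V_t\le2R$, and $x_t\in[\delta,2\delta]$.
Adding $z$ does not change the motion up to such a time $t$. Therefore
\[
|D_z\phi(\zeta)|^2\le3\Psi_t(\xi+w)+3\Psi_t(\xi+w+z)+3|D_{(x_t,v)}\phi(\zeta_t)|^2 .
\]

\emph{Integration.} Average over these $t$, over the admissible $w$ and over $y$.
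The three normalizations cost a factor
$\lesssim\delta^{-1}T^{2\eps}b^{-1}=T^{5\eps}$. Then integrate in $v$ and take
expectations. Since $w$ is the only fast particle of $\xi+w$ in $N$, the Mecke
formula shows that the image of $\PP\otimes\lambda$ under $(\xi,w)\mapsto\xi+w$,
restricted to the pairs considered here, is at most $\PP$.

Fix $t\le1$. The first term contributes $\lesssim\cE(\phi)$. The second contributes
$\lesssim\cE(\phi)/f(R)$, by the Mecke formula in $z$, since $N$ then holds at most
$k+1$ slow particles. In the third we change variable from $y$ to $x_t$ and use
stationarity and \eqref{iso1}, which gives $\lesssim T^{5\eps}\cE(\phi)$.
\end{proof}

\subsection{Record times}

When the body first approaches a very slow particle from the left, it has stayed
on the left of that particle's line for a long time. Put
\[
\tau=T^{0.998},\qquad v_*=2\ell^2\tau^{-1/2},\qquad
\mathcal P=\{Q_{-s}\le v_*s\ \text{ for all }0\le s\le\tau\}.
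\]
We show that $\mathcal P$ forces an unusual configuration of particles that have no
effect on the future, except on an event of probability well below $T^{-1/2}$.

\begin{lem}\label{record}
There is an event $\mathcal H$, depending only on the outgoing particles outside
$K$, such that
\[
\PP(\mathcal H)\le T^{-100\eps},\qquad\PP(\mathcal P\setminus\mathcal H)\le T^{-0.51}.
\]
\end{lem}

\begin{proof}
By time reversal we may replace $Q_{-s}$ by $Q_s$, and outgoing by incoming. In
this proof we ignore events of total probability $O(T^{-10})$.

Let $n=\lfloor T^{0.995}\rfloor$, and define on $[0,n]$
\[
X(s)=(X_1+\us^2X_{|v|})(\lfloor s\rfloor),\qquad
Z(s)=(Z_1-\us^2Z_{|v|})(\lfloor s\rfloor).
\]
By \eqref{count2} at integer times and the bound $|V|<R$,
\begin{equation}\label{XZ}
\sup_{s\le n}|2Q_s-X(s)-Z(s)|\le T^{0.251}.
\end{equation}
By \eqref{cov}, the steps of the random walks $X$ and $Z$ have variances
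$\beta_+^2=\os^2+3\us^2$ and $\beta_-^2=\os^2-\us^2$. Thus
\begin{equation}\label{ratio}
\frac{\beta_+}{\beta_-}=\sqrt{\frac{4+3\pi}{4-\pi}}>3.95 .
\end{equation}
We shall need no information on the joint law of $X$ and $Z$.

The steps have exponential moments. By \cite{KMT}, such a walk with step variance
$\beta^2$ can be coupled with $\beta W$ so that their maximal distance over $n$
steps exceeds $C\log n+x$ with probability at most $Ce^{-x/C}$. So there are
standard Wiener processes $W^\pm$ with $|X-\beta_+W^+|\le\ell^2$ and
$|Z+\beta_-W^-|\le\ell^2$ on $[0,n]$.

Let $L=0.49\,\ell$ and $n_0=ne^{-L}$, so that $\sqrt{n_0}\ge T^{0.252}$. For a path
$w$ starting at $0$, put
\[
\Phi(w)=\Bigl(\int_{n_0}^n\bigl(\sup_{s\le t}w(s)\bigr)^2\,\frac{dt}{t^2}\Bigr)^{1/2}.
\]
The reflection principle gives $\E\Phi(W)^2=L$. Hardy's inequality gives
$|\Phi(w+h)-\Phi(w)|\le2\|\dot h\|_{L^2}$ when $h(0)=0$. The Gaussian Poincar\'e and
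concentration inequalities \cite{Le} then yield
\begin{equation}\label{conc}
\sqrt{L-4}\le\E\Phi(W)\le\sqrt L,\qquad
\PP\bigl(\pm(\Phi(W)-\E\Phi(W))\ge x\bigr)\le e^{-x^2/8}\quad(x\ge0).
\end{equation}

Let $X'$ be obtained from $X$ by omitting the particles in $K$, so that
$|X-X'|\le\ell^7$. Set
\[
\mathcal H=\{\Phi(X')\le0.99\,\beta_+\sqrt L\}.
\]
This event depends only on the incoming particles outside $K$. It implies
$\Phi(W^+)\le0.99\sqrt L+o(1)$. By \eqref{conc}, this has probability at most
$e^{-0.009^2L/8}\le T^{-400\eps}$.

For $n_0\le t\le n$, both $v_*t$ and $T^{0.251}$ are $o(\sqrt t)$, uniformly. So on
$\mathcal P$, \eqref{XZ} gives $\Phi(X)\le\Phi(-Z)+o(\sqrt L)$. On
$\mathcal P\setminus\mathcal H$, \eqref{ratio} then forces $\Phi(W^-)\ge3.9\sqrt L$. By
\eqref{conc}, this has probability at most $e^{-2.9^2L/8}\le T^{-0.515}$.
\end{proof}

\subsection{Estimate of the memory}\label{secmemory}

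\begin{proof}[Proof of Proposition \ref{decouple}]
\emph{Choice of $r$.} By Lemma \ref{dirichlet} and Fubini's theorem, some
$r'\in[r-T^{0.999},r]$ satisfies
\begin{equation}\label{goodr}
\cE(\phi_{r'})+\int_0^\tau\cE(\phi_{r'-t})\,dt\lesssim T^{-0.001}.
\end{equation}
By Lemma \ref{apriori}, $\E|F_r-F_{r'}|\lesssim T^{-0.0005}$. There is nothing more
to prove if $r'\le0$, so we assume that $r=r'>0$.

\emph{Reduction to the trapped particles.} Let $\xi^0$ consist of $V$ and the
points of $\omega$ in $K$. By Lemma \ref{trap} and \eqref{markov}, the covariance to
be estimated is at most $(\Var\E[F_r\mid\xi^0])^{1/2}+O(T^{-100})$. Since
$\E[F_r\mid\xi^0]=\E[\phi_r\mid\xi^0]$, the Poincar\'e and Jensen inequalities give
\[
\Var\E[F_r\mid\xi^0]\le\E|\phi_r(V,\omega)-\phi_r(\tilde V,\omega)|^2
+\int_K\E|D_z\phi_r|^2\,\lambda(dz).
\]
The first term is $\lesssim\delta$, by \eqref{iso2} and \eqref{goodr}. In the
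second, the points with $|x|\le2b$ contribute $O(b)$. The two sides of the body
contribute equally, because reflection replaces $\phi_r$ by its conjugate. It
therefore suffices to prove
\begin{equation}\label{goal}
I:=\int_{K\cap\{x>2b\}}\E|D_z\phi_r|^2\,\lambda(dz)\lesssim T^{-\eps/4}.
\end{equation}
Indeed, the covariance is then $\lesssim T^{-\eps/8}$, hence at most $T^{-c}$.

\emph{Transport to the first approach.} Put
\[
\chi(\zeta,z)=\ind\{z\in K,\ x>2b\}\,\overline{D_z\phi_r(\zeta)} .
\]
Since $D_z\phi_r=\E[D_zF_r\mid\zeta]$ for slow $z$, we have
$I=\int\E[\chi\,D_zF_r]\,d\lambda$.

Fix $v$ and $y\in[b,2b]$, and let $m_t=\max_{0\le s\le t}(Q_s-vs)$. The line
$z=(x,v)$ first comes within distance $y$ of the body at the time $t$ when $m_t$
reaches $x-y$. Until then, adding $z$ has no effect on the motion. So
\[
D_zF_r(\xi)=e^{i\theta Q_t}\,D_{(y,v)}F_{r-t}(\xi_t)
\]
if $t\le r$, and $D_zF_r=0$ otherwise. The change of variable from $x$ to $t$ turns
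$dx$ into
\[
dm_t=(V_t-v)_+\,\ind\{Q_t-vt=m_t\}\,dt .
\]
Averaging over $y$, we obtain
\[
I=\int f(v)\,dv\ \frac1b\int_b^{2b}dy\ \E\int_0^r
\chi\bigl(\zeta_0,(m_t+y,v)\bigr)\,e^{i\theta Q_t}\,D_{(y,v)}F_{r-t}(\xi_t)\,dm_t .
\]

For fixed $t$, every factor other than $D_{(y,v)}F_{r-t}(\xi_t)$ is a function of
$(\zeta_s)_{0\le s\le t}$. Their product is at most $4R$ unless $|V_t|>R$. By
\eqref{markov} at time $t$ and \eqref{added}, we may replace $F_{r-t}$ by
$\phi_{r-t}$, with a total error $O(T^{-10})$.

Next, $(m_t+y,v)\in K$ implies $(m_t,v)\in K$. The measure
\[
d\nu=\ind_K(m_t,v)\,f(v)\,dm_t\,dv\,d\PP,\qquad0\le t\le r,
\]
has mass at most $\lambda(K)\lesssim1$ and is carried by $\{v\le V_t\}$. Write
$J_r$ for $J_{\phi_r}$. The Cauchy--Schwarz inequality and \eqref{defJ} give
\begin{equation}\label{Isq}
I^2\lesssim T^{-\eps/2}+\int J_{r-t}(\zeta_t,v)\,d\nu .
\end{equation}
As $\nu(\cR^c)\le\lambda(K)T^{-100}$, we may restrict the integral to $\cR$, where
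$dm_t\le2R\,dt$.

\emph{Early approaches.} By stationarity, Lemma \ref{cluster} and \eqref{goodr}, the
times $t\le\tau$ contribute $\lesssim T^{10\eps-0.001}$ to \eqref{Isq}.

\emph{Late approaches.} Let $t>\tau$. Almost everywhere for $\nu$, we have
$m_t=Q_t-vt$ and $(m_t,v)\in K$. So $|v|t\le\ell^4/|v|+\ell^2\sqrt t$, which gives
$|v|\le v_*$. Moreover $Q_{t-s}-Q_t\le-vs\le v_*s$ for $0\le s\le t$, so
$\xi_t\in\mathcal P$. By stationarity, the late times contribute at most
\[
2R\int_0^Tdu\int_{-R}^R\E[J_u(\zeta,v)\ind_{\mathcal H}]\,dv
+16R\,T\,v_*\,\PP(\mathcal P\setminus\mathcal H).
\]
By Lemma \ref{record}, the second term is $\lesssim T^{1-0.499-0.51}=T^{-0.009}$.

For the first term, define $\hat J_u$ like $J_u$, but delete the outgoing particles
outside $K$ before computing $F_u$. By Lemma \ref{trap} and \eqref{added},
$\int_{-R}^R\E|J_u-\hat J_u|\,dv\le T^{-40}$. The variable $\hat J_u$ is independent
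of $\mathcal H$. Hence, by Lemmas \ref{record}, \ref{cluster} and \ref{dirichlet},
the first term is
\[
\lesssim\PP(\mathcal H)\,T^{10\eps}\int_0^T\cE(\phi_u)\,du+T^{-9}\lesssim T^{-90\eps}.
\]
Thus \eqref{Isq} gives $I^2\lesssim T^{-\eps/2}$, which is \eqref{goal}.
\end{proof}

\subsection{Improvement of the variance bounds}

For times polynomial in $M$ we use a martingale and its time reversal, as in
\cite{LZ,DFGW}.

\begin{proof}[Proof of Proposition \ref{poly}]
Constants may now depend on $q$, and we may assume that $M$ is large. Let
\[
\eta^2=\frac{100\,q\log M}{M},\qquad
\mathcal A=\Bigl\{\sup_{0\le s\le t}|V_s|<\eta\Bigr\},\qquad
\|Y\|^2=\E[Y^2\ind_{\mathcal A}].
\]
By \eqref{speed}, $\PP(\mathcal A^c)\le Ct^{-24}$. We describe the velocities before
a collision by
\[
u=v-V,\qquad y=\frac{MV+v}{\sqrt{M+1}} .
\]
The collision maps $(u,y)$ to $(-u,y)$. We call it \emph{hard} if $|u|>2\eta$. For a
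function $\psi(u,y)$ bounded by $C(1+|u|+|y|)^C$, put
\[
\mathcal L\psi(V)=\int_{|u|>2\eta}\psi\,|u|\,f(V+u)\,du,\qquad
\langle\psi\rangle=\E\,\mathcal L\psi(V).
\]
When $v$ has density $f$ and is independent of $V$, the variables $u$ and $y$ are
independent centred Gaussians with variances $1+1/M$ and $1$. In particular,
\begin{equation}\label{u2}
\langle u^2\rangle=\us^{-2}(1+1/M)^{3/2}+O(\eta^4).
\end{equation}

\emph{An orthogonality relation.} Let $S(\psi)$ be the sum of $\psi$ over the hard
collisions in $[0,t]$, and let $I(\psi)=\int_0^t\mathcal L\psi(V_s)\,ds$. We claim that
\begin{equation}\label{pyth}
\|S(\psi)\|^2+\|I(\psi)\|^2=t\langle\psi^2\rangle+O(1)
\qquad\text{if $\psi$ is odd in $u$.}
\end{equation}
Stop the process when $|V|$ first reaches $\eta$. Until then, a hard collision has
$|v|>\eta$. It is therefore the first collision of its particle, because the
velocity of a recolliding particle is an average of $V$. Adding a particle does
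not change the path before its first collision, and $dx=|v-V_s|\,ds$ at the
meeting time $s$. So, by the Mecke formula, hard collisions have predictable
intensity $|v-V_{s-}|f(v)\,dv\,ds$.

Hence the stopped process $S-I$ is a martingale with bracket
$\int\mathcal L(\psi^2)(V_s)\,ds$. Its fourth moment is $O(t^2)$, by the
Burkholder--Rosenthal inequality. This gives $\|S-I\|^2=t\langle\psi^2\rangle+O(1)$.
Finally, the map $(V_s)\mapsto(V_{t-s})$ preserves the law of the process, the event
$\mathcal A$ and the variable $I$, and it changes the sign of $S$. So
$\E[SI\ind_{\mathcal A}]=0$, and \eqref{pyth} follows.

\emph{Choice of $\psi$.} We look for $\psi=u\,h(y)$, with $h$ a polynomial, such that
$\mathcal L\psi$ is almost linear. With $\mu=M^{-1/2}$ and $x=\sqrt M\,V$,
\[
\mathcal L(uh)=\int_{|u|>2\eta}u|u|\;
h\Bigl(\sqrt{1+\mu^2}\,x+\frac{\mu u}{\sqrt{1+\mu^2}}\Bigr)f(u+\mu x)\,du .
\]
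For fixed $\eta$ and $x$, this is a smooth odd function of $\mu$. Its derivative at
$0$ is $c_\eta(h'-xh)$, where $c_\eta=\int_{|u|>2\eta}|u|^3f\ge1$. Its Taylor
coefficients are polynomials in $x$, and the remainders have polynomial bounds in
$x$, uniformly in $\eta$. For the Hermite polynomials, defined by $H_0=1$ and
$H_{j+1}=xH_j-H_j'$, we get
\[
\sqrt M\,\mathcal L(uH_j)=-c_\eta H_{j+1}(x)+M^{-1}P_j(x)+O_{L^2}(M^{-q}),
\]
where $P_j$ is a polynomial whose degree and coefficients are bounded in terms of
$j$ and $q$.

Start from $h=1$. Cancel each component $H_i$, $i\ge2$, of $\sqrt M\mathcal L(uh)$ by
adding a multiple of $H_{i-1}$ to $h$, and repeat. Each round gains a factor $1/M$.
After $\lceil q\rceil$ rounds we have $h=1+h_1/M$, where $h_1$ has bounded degree,
bounded coefficients and Gaussian mean zero, and
\begin{equation}\label{corr}
\mathcal L\psi=-\kappa V+O_{L^2}(M^{-q-1/2})
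\end{equation}
for some number $\kappa$. There is no constant term because $\langle\psi\rangle=0$.

Multiply \eqref{corr} by $V=y/\sqrt{M+1}-u/(M+1)$ and take expectations. Using the
independence of $u$ and $y$, we find
\[
\kappa=\frac{M}{M+1}\langle u^2\rangle+O(M^{-2}),\qquad\text{and also}\qquad
\langle\psi^2\rangle=\langle u^2\rangle+O(M^{-2}).
\]
By \eqref{corr}, $I(\psi)=-\kappa Q_t+O_{L^2}(1)$. So \eqref{u2} and \eqref{pyth} give
\begin{equation}\label{almost}
\frac{\E Q_t^2}{t}=\us^2\sqrt{1+\frac1M}
+O\Bigl(\eta^4+\frac{\|S(\psi)\|^2}{t}+t^{-1/2}\Bigr).
\end{equation}

\emph{The sum $S(\psi)$.} By \eqref{pyth} applied to $uh_1$, we have
$\|S(\psi)\|\le\|S(u)\|+C\sqrt t/M$. Let $g(v)=|v|\ind\{|v|\le3\eta\}$ and
$\psi_g=\tilde g(v)-\tilde g(v')$, which is odd in $u$. On $\mathcal A$, a collision
that is not hard has $|v|,|v'|\le3\eta$, so that $v-v'=\psi_g$. In every collision
$v-v'=(1+a)u$. Conservation of momentum therefore reads, on $\mathcal A$,
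\[
M(V_t-V_0)=(1+a)S(u)-S(\psi_g)+\sum_{\text{all collisions}}\psi_g .
\]

The left side has norm at most $2\sqrt M$. Since $\langle\psi_g^2\rangle\le C\eta^4$,
\eqref{pyth} gives $\|S(\psi_g)\|\le C(\eta^2\sqrt t+1)$. The last sum telescopes
along the collisions of each particle. By \eqref{count1} with $s=n=T=t$, it equals
$X_g(t)-Z_g(t)+O(t^{1/3})$. By \eqref{cov}, $X_g(t)$ and $Z_g(t)$ have norm at most
$C\eta^2\sqrt t$. The exceptional event of Lemma \ref{count} is harmless, because
$\E[S(u)^4\ind_{\mathcal A}]\le Ct^4$. Altogether,
\[
\|S(\psi)\|^2\le C(\eta^4t+M+t^{2/3}).
\]
Inserting this into \eqref{almost} proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Write $\mathcal D(t)=\E Q_t^2$, and let $T=s+t\ge M^p$ with $s,t\ge0$. Proposition
\ref{decouple}, with $Y=e^{-i\theta Q_{-s}}$, gives
\[
\bigl|\E e^{i\theta Q_T}-\E e^{i\theta Q_s}\;\E e^{i\theta Q_t}\bigr|\le T^{-c}.
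\]
The three displacements are symmetric, and by Lemma \ref{apriori} their fourth
moments are at most $C\ell^8T^2$. Expanding at $\theta^2=T^{-1-c/2}$, we get
\[
|\mathcal D(s+t)-\mathcal D(s)-\mathcal D(t)|\le C\ell^8T^{1-c/2}\le C(s+t)^{1-c/3}.
\]
It follows that $\lim_j2^{-j}\mathcal D(2^jt)$ exists for every $t>0$ and is additive
in $t$. Being nonnegative, it has the form $\sigma_M^2t$. Summing the dyadic errors
gives
\[
|\mathcal D(t)/t-\sigma_M^2|\le Ct^{-c/3}\qquad(t\ge M^p).
\]

Take $q=\max(p,6/c)$. For $t\ge M^q$, the ratio $\mathcal D(t)/t$ differs from its
value at $t=M^q$ by at most $CM^{-2}$. Proposition \ref{poly} now gives \eqref{main}
for all $t\ge M$. Letting $t\to\infty$ gives \eqref{expansion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Fix $t>0$ and apply Lemma \ref{count} with $s=n=T=At$. The variable $M(V_s-V_0)$
has $L^2$ norm at most $2\sqrt M=o(\sqrt A)$. All the terms in \eqref{count2} have
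fourth moments $O(A^4)$, so the exceptional event is negligible. Thus, in $L^2$,
\[
2Q_s=X_1(s)+Z_1(s)+o(\sqrt A),\qquad X_{|v|}(s)=Z_{|v|}(s)+o(\sqrt A).
\]
By \eqref{cov},
\[
\E[Q_sX_{|v|}(s)]=\tfrac12\E[X_1(s)X_{|v|}(s)]+\tfrac12\E[Z_1(s)Z_{|v|}(s)]+o(A)=s+o(A),
\]
and $\E X_{|v|}(s)^2=\us^{-2}s$. Hence, by Theorem \ref{thm2},
\[
\E\bigl(Q_s-\us^2X_{|v|}(s)\bigr)^2=\E Q_s^2-\us^2s+o(A)=o(A).
\]
This proves \eqref{pathwise}. The process $\us^2X_{|v|}$ is a fixed compound Poisson
process of variance $\us^2$ per unit time, so the finite-dimensional distributions
converge to those of $\us W$.

For tightness on $[0,t]$, use the first relation of \eqref{count2} at all integer
times up to $n=At$. The rescaled walks $X_1$ and $Z_1$ are tight by Donsker's
theorem. On $\cR$, the body moves by at most $R$ between consecutive integer times.
\end{proof}

\section{Comments}

The region $K$ enters twice. It reduces the memory to a power of $\log T$
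particles, and it places the event $\mathcal H$ among particles that do not affect
the future. For the late approaches we need the exponent $0.51$ in Lemma
\ref{record} to exceed $1/2$. This is where the numerical ratio \eqref{ratio} is
used.

Proposition \ref{decouple} also identifies $\sigma_M^2$ as the variance of a Wiener
limit at each fixed $M\ge M_0$. Cut each of finitely many intervals, of length of
order $A$, into $\lceil A^{c/2}\rceil$ equal blocks. The joint characteristic
function of the rescaled increments factorizes over the blocks up to
$O(A^{-c/2})$. Expanding each factor to second order gives the Gaussian limit, and
tightness follows as above.

The large mass is used so that particles too fast to be caught again by the body
still arrive at a rate that is only a small negative power of $T$. Our value of
$M_0$ is very large and has not been optimized. This does not affect Theorem
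\ref{thm1}, but it means that we prove nothing about $\sigma_M$ for moderate or
small masses.

The term $1/(2M)$ in \eqref{expansion} comes from the hard collisions alone.
Recollisions contribute at most $O(M^{-2}\log^2M)$. We expect the logarithm to be
removable and recollisions to enter the coefficient of $M^{-2}$, but we have not
proved this.

\appendix

\section{Appendix: A priori bounds on the motion}\label{appA}

\begin{proof}[Proof of Lemma \ref{apriori}]
If $\sup_{[0,t]}|V|\ge\eta$, then either $|V_t|\ge\eta$, or the body has speed at
least $\eta$ just before some collision in $(0,t]$. In the second case, every
sufficiently fine time grid, of mesh $h$, contains a time at which $|V|\ge\eta$ and
some particle satisfies $0<x/(V-v)\le h$. By stationarity and Fatou's lemma, this
case has probability at most
\[
t\,\E\Bigl[\ind\{|V|\ge\eta\}\int|v-V|f(v)\,dv\Bigr]\le Ct\,e^{-M\eta^2/4}.
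\]
This proves \eqref{speed}. Since $MR^2/4\ge150\,\ell$, we may assume from now on
that $|V|<R$ on $[-2T,2T]$.

Let $n\le4T$ be a positive integer and let $D=\frac12\ell^2\sqrt n$. Suppose that the
body advances by at least $D$ between two integer times in $[-2T,2T]$ at distance
$n$. Shift the first of them to $0$, and let $m\le n$ be the first positive integer
with $Q_m\ge D$. Then $Q_s\le Q_m+R$ on $[0,m]$.

Every particle that has $v<0$ and $0<x<D+|v|m$ at time $0$ collides during $[0,m]$.
Tracing it back from time $m$ to its last collision, we see that at time $m$ it
satisfies $0<x\le v_+m+R$. So the number of points of $\omega_0$ in the first region
is at most the number of points of $\omega_m$ in the second.

These two numbers are Poisson, with means $m/\sqrt{2\pi}+D/2$ and
$m/\sqrt{2\pi}+R$. One of them must deviate from its mean by at least $D/5$. This
has probability at most
\[
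C\exp\Bigl(-\frac{D^2}{C(n+D)}\Bigr)\le Ce^{-\ell^2/C}.
\]
Sum over $m$, $n$ and the starting time, and use reflection. This gives
$|Q_t-Q_s|\le\frac12\ell^2\sqrt{|t-s|}$ at integer times, with the required
probability. The bound $|V|<R$ handles the remaining times.
\end{proof}

\section{Appendix: Conservation laws}\label{appB}

\begin{proof}[Proof of Lemma \ref{count}]
Let $\bar g=\int gf$. The freely transported configuration
$\omega^*=\{(x+vs,v):(x,v)\in\omega_0\}$ is again Poisson with intensity $\lambda$.
We work on $\cR$ and assume that each of $\omega_0,\omega_s,\omega_n$ has at most
$\ell^6$ points in $K$. We also assume that, for all $|r|\le\ell^2\sqrt T$, the set
$K+(r,0)$ holds at most $\ell^6$ points of $\omega^*$, and that
\begin{equation}\label{B1}
\sum_{(x,v)\in\omega^*}g(v)\bigl(\ind\{x>0\}-\ind\{x>r\}\bigr)
=\bar g\,r+O(T^{1/4}\ell^2).
\end{equation}
For integer $r$, and with $K$ widened by one unit in $x$, Bernstein's inequality
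bounds each failure probability by $Ce^{-\ell^2/C}$. The other values of $r$ follow
by monotonicity.

A particle belongs to $\mathcal C_s$ exactly when its initial line meets the path
during $[0,s]$. By Lemma \ref{trap}, all but $2\ell^6$ of these lines are incoming
at time $0$ and outgoing at time $s$, and the exceptions have $|v|\le R$. The
non-exceptional lines cross from one side of the body to the other, in the
direction of $v$. Conversely, every line that changes side meets the path. Hence
\[
\sum_{\mathcal C_s}\tilde g(v(0))
=\sum_{(x,v)\in\omega_0}g(v)\bigl(\ind\{x+vs>Q_s\}-\ind\{x>0\}\bigr)+O(\ell^7).
\]
With $0$ in place of $Q_s$, the sum on the right is $X_g(s)$. So \eqref{B1} gives
\begin{equation}\label{B2}
\sum_{\mathcal C_s}\tilde g(v(0))=X_g(s)-\bar g\,Q_s+O(T^{1/4}\ell^2),
\end{equation}
outside an event of probability $2T^{-100}$.

Apply \eqref{B2} to the motion run backwards from time $n$, for the durations $n$
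and $n-s$, and subtract. This gives
\begin{equation}\label{B3}
\sum\tilde g(v(s))=Z_g(s)-\bar g\,Q_s+O(T^{1/4}\ell^2),
\end{equation}
where the sum is over the particles of $\mathcal C_s$ that do not collide during
$[s,n]$. The other particles of $\mathcal C_s$ lie in $K$ at time $s$, by Lemma
\ref{trap}. So \eqref{B3} also holds for the sum over all of $\mathcal C_s$.

Subtracting \eqref{B3} from \eqref{B2} proves \eqref{count1}. For $g=|v|$, the left
side of \eqref{count1} equals $M(V_s-V_0)$, by conservation of momentum.

Finally, by Lemma \ref{trap}, all but $2\ell^6$ particles of $\mathcal C_s$ are
incoming at time $0$ and outgoing at time $s$. As particles do not change side,
these satisfy $\sgn v(s)=-\sgn v(0)$. Adding \eqref{B2} and \eqref{B3} for $g=1$
gives the first relation of \eqref{count2}.
\end{proof}

\end{document}
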